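\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\Ad{\mathbf{A}_K}
\newcommand\Dfour{{\mathbf D}_4}
\newcommand\Dfive{{\mathbf D}_5}
\newcommand\Esix{{\mathbf E}_6}
\newcommand\tS{{\widetilde S}}
\newcommand\OO{\mathcal{O}}
\newcommand\BB{\mathcal{B}}
\newcommand\LL{\mathcal{L}}
\newcommand\EE{\mathcal{E}}
\newcommand\N{\mathfrak{N}}
\newcommand{\id}[1]{\mathfrak{#1}}
\newcommand\p{\id p}
\newcommand\dd{\,\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}
\setcounter{tocdepth}{1}

\title[Manin's conjecture for cubic surfaces of types $\mathbf D$ and $\mathbf E$]
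{On Manin's conjecture for cubic surfaces of types $\Dfour$, $\Dfive$ and $\Esix$
over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Over an arbitrary number field, we establish Manin's conjecture with Peyre's
  constant for every cubic surface, split or not, that has a singularity of
  type $\Dfour$, $\Dfive$ or $\Esix$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cubic surfaces have been a test case for Manin's conjecture since its
formulation \cite{FMT}. Let $S\subset\PP^3_K$ be a cubic surface over a number
field $K$, with at most rational double points and with a smooth rational
point. Let $U$ be the complement of its lines and $H$ the exponential Weil
height relative to $K$. The conjecture concerns
\begin{equation*}
  N_{U,H}(B):=|\{x\in U(K)\mid H(x)\le B\}|.
\end{equation*}
Possibly after the removal of a thin set, this number should be asymptotic to
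$c_{S,H}B(\log B)^{\rho-1}$. Here $\rho$ is the Picard rank of the minimal
desingularization $\tS$, and $c_{S,H}$ is Peyre's constant \cite{Pey}.

This is open for every smooth cubic surface. For the toric cubic surfaces, of
type $3\mathbf A_2$, it holds over all number fields \cite{BT}. Over $\QQ$,
universal torsors have led to proofs for split surfaces of types $\Esix$
\cite{BBD}, $\Dfive$ \cite{BrD}, $2\mathbf A_2+\mathbf A_1$ \cite{LB1},
$\mathbf A_5+\mathbf A_1$ \cite{BaD} and $\Dfour$ \cite{LB2}. Cayley's cubic is
treated in the recent preprint \cite{Zh}.

Much less is known over other fields. Derenthal and Frei \cite{DF} proved the
conjecture for the $\Esix$ surface over imaginary quadratic fields. The torsor
method was later extended to arbitrary number fields for certain del Pezzo
surfaces of degrees four and five \cite{FP,DP,BeD}.

Here we treat all number fields and all cubic surfaces with a rational double
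point that is not of type $\mathbf A$. There is no assumption on the Galois
action on the lines.

\begin{theorem}\label{thm:main}
  Let $K$ be a number field, and let $S\subset\PP^3_K$ be a cubic surface with a
  singularity of type $\Dfour$, $\Dfive$ or $\Esix$. For $B\ge3$, we have
  \begin{equation*}
    N_{U,H}(B)=c_{S,H}B(\log B)^{\rho-1}+O\big(B(\log B)^{\rho-2}\log\log B\big),
  \end{equation*}
  where $c_{S,H}>0$ is Peyre's constant
  \begin{equation*}
    c_{S,H}=\frac{\alpha(\tS)}{|\Delta_K|}\cdot\lim_{s\to1}(s-1)^\rho L(s)\cdot
    \prod_{v\mid\infty}\omega_v\cdot\prod_\p\frac{\omega_\p}{L_\p(1)}.
  \end{equation*}
  Here, $\Delta_K$ is the discriminant of $K$ and $L(s)=\prod_\p L_\p(s)$ is the
  Artin $L$-function of $\Pic\tS_{\overline K}$. The constant $\alpha(\tS)$ and
  the local densities $\omega_v$ are given in \eqref{eq:constants}.
\end{theorem}

The implied constant depends on $K$ and $S$. In types $\Dfive$ and $\Esix$, we
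have $\rho=7$, and the theorem contains the main result of \cite{DF}. Type
$\Dfour$ comprises two geometric isomorphism classes, each with forms of Picard
rank $3$, $5$ and $7$. Le Boudec \cite{LB2} treats one split form over $\QQ$,
with a weaker error term. Our argument does not reach smooth cubic surfaces, and
we prove nothing about singularities of type $\mathbf A$.

The proof occupies Sections \ref{sec:passage}--\ref{sec:proof_main}. Each of our
surfaces contains an affine plane, so we count the points of the lattice
$K^2\subset\Ad^2$ in a region defined by the height. No fundamental domain for
the units is needed. Such regions were studied by Chambert-Loir and Tschinkel
\cite{CLT1,CLT2}. In contrast to \cite{CLT1}, our height is not invariant under
an open group of finite adelic translations. Instead, we cut the region into
translates of adelic boxes whose shape varies with the point. The difficulty is
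to show that few of these boxes are badly skewed with respect to $K^2$. In type
$\Dfour$, a skewed box produces a value of a binary cubic form with an unusually
large square factor. Such values are controlled by the following estimate,
proved in Section \ref{sec:squares}.

\begin{theorem}\label{thm:squares}
  Let $F=K[\theta]$ be a cubic \'etale $K$-algebra, with $\theta$ integral. For
  $y\in\PP^1(K)$, put $\id m(y):=(y_1-\theta y_2)(y_1\OO_F+y_2\OO_F)^{-1}$. Let
  $\id n$ be an ideal of $\OO_F$ and $Y\ge1$. The number of $y\in\PP^1(K)$ with
  $H(y)\le Y$ and $\id m(y)=\id n\id c^2$ for some ideal $\id c$ is
  \begin{equation*}
    \ll_{K,\theta}\tau(\id n)\big(1+(Y/\N\id n)^{1/2}\big).
  \end{equation*}
\end{theorem}

The idea of playing a linear count against a count on conics goes back to
Heath-Brown's work on Cayley's cubic \cite{HB}. Over $\QQ$, it also underlies
the work on $\Dfour$ in \cite{Br,LB2}. Averaging over quadratic residues, which
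we use in types $\Dfive$ and $\Esix$, appears in \cite{BBD,BrD,DF}.

\subsection{Notation}
Let $d:=[K:\QQ]$. Ideals are integral and of finite index, $\N$ is the absolute
norm, $\tau$ the divisor function and $\phi$ Euler's function. The absolute
values $|\cdot|_v$ are normalized so that the product formula holds, and
$\|\cdot\|_v$ is the maximum norm. A \emph{ball of size $R$} is a set
$\{x\in K_v\mid |x-x_0|_v\le R\}$. We put $p_v:=\N\p$ if $v=\p$ is finite, and
$p_v:=2$ if $v\mid\infty$. The Haar measure on $K_v$ gives $\OO_v$ volume $1$, and
is Lebesgue measure on $\RR$ and twice Lebesgue measure on $\CC$. On $\Ad$, we
use $|\Delta_K|^{-1/2}$ times the product measure, so that $K$ has covolume $1$.

``Semi-algebraic'' always means semi-algebraic of complexity bounded in terms of
$K$ and $S$. We assume that $B$ is large, and write
\begin{equation*}
  \LL:=\log B,\qquad \EE:=B\LL^{\rho-2}\log\LL.
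\end{equation*}

\section{Square factors of binary cubic forms}\label{sec:squares}

We use the following theorem of Browning and Swarbrick Jones
\cite[Theorem~2.3]{BSJ}. Consider a conic defined by a symmetric $3\times3$
matrix over $\OO_K$ with determinant $\Delta\ne0$, and let $\Delta_0$ be the
ideal generated by its $2\times2$ minors. Let $R_{i,v}\ge1$, for $1\le i\le3$ and
$v\mid\infty$, have product $R$. The number of points on the conic that have a
representative $x\in\OO_K^3$ with $|x_i|_v\le R_{i,v}$ is
\begin{equation}\label{eq:conic}
  \ll_K\tau(\Delta)\Big(1+\big(R\,\N\Delta_0^{3/2}/\N\Delta\big)^{1/3}\Big).
\end{equation}
In \cite{BSJ}, the coordinates must generate an ideal from a fixed system of
class representatives. Dividing $x$ by a suitable scalar achieves this, and
enlarges the $R_{i,v}$ by at most a constant factor.

\begin{proof}[Proof of Theorem \ref{thm:squares}]
  We may assume that some $y$ is counted. Represent each such point by a vector
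  in $\OO_K^2$ whose conjugates are $\ll Y^{1/d}$ and whose coordinates generate
  an ideal $\id a$ from a fixed finite set. The class group of $\OO_F$ and
  $\OO_F^\times/\OO_F^{\times2}$ are finite. Hence
  \begin{equation*}
    y_1-\theta y_2=\delta\gamma^2,\qquad \gamma\in\id b^{-1},\qquad
    \delta\OO_F=\id a\id n\id b^2,
  \end{equation*}
  where $\id b$ lies in a fixed finite set and $\delta$ takes $O(1)$ values. We
  fix $\delta$. After multiplying it by the square of a unit, its conjugates
  have comparable size within each field factor of $F$.

  Fix a $K$-basis of $F$ compatible with these factors. Up to a fixed
  denominator, the coordinates of $\gamma$ are integral and satisfy bounds
  $R_{i,v}\gg1$ with $R\ll(Y^3/\N\id n)^{1/2}$. Let $f$ be the characteristic
  polynomial of $\theta$. Since $\Tr(\theta^j/f'(\theta))=0$ for $j=0,1$, we have
  \begin{equation*}
    \Tr_{F|K}\big(\delta\gamma^2/f'(\theta)\big)=0.
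  \end{equation*}
  The point of this conic given by $\gamma$ determines $y$.

  The matrix of the conic is a fixed matrix times that of multiplication by
  $\delta$, so $\N\Delta\asymp\N\id n$. The image of $\OO_K[\theta]$ in
  $\OO_F/\id m(y)$ is a cyclic $\OO_K$-module. Therefore $\OO_F/\id n$ and
  $\OO_F/\delta\OO_F$ have cyclic submodules of bounded index. This gives
  $\N\Delta_0\ll1$ and $\tau(\Delta)\ll\tau(\id n)$, and the theorem follows from
  \eqref{eq:conic}.
\end{proof}

\section{Lattice points in adelic boxes}\label{sec:boxes}

Let $m\in\{1,2\}$. A \emph{box} in $\Ad^m$ is a set $\BB=\prod_v\BB_v$ with
$\BB_v=\{x\mid\|\gamma_v^{-1}x\|_v\le1\}$, for some $\gamma\in\mathrm{GL}_m(\Ad)$.
For $w\in K^m\smallsetminus\{0\}$, we put
\begin{equation*}
  V(\BB):=\prod_v|\det\gamma_v|_v,\qquad
  V(\BB,w):=\prod_v\|\gamma_v^{-1}w\|_v^{-1},\qquad
  V^*(\BB):=\max_wV(\BB,w).
\end{equation*}
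We call $V(\BB)$ the \emph{size} of $\BB$. Thus $V(\BB,w)$ is the size of the
section of $\BB$ by the line through $w$. A translate of a box in $\Ad$ is an
\emph{adelic ball}.

\begin{lemma}\label{lem:box}
  Let $\Omega$ arise from a translate of $\BB$ by replacing its archimedean part
  by a semi-algebraic subset. With $V=V(\BB)$ and $V^*=V^*(\BB)$, we have
  \begin{equation*}
    |K^m\cap\Omega|-\vol\Omega\ll
    \begin{cases}
      1+V^{1-1/d}&\text{ if }m=1,\\
      1+V^*+V(V^*/V)^{1/d}&\text{ if }m=2.
    \end{cases}
  \end{equation*}
\end{lemma}

\begin{proof}
  The conditions at the finite places define a coset of an $\OO_K$-lattice. Let
  $\mu_1\le\dots\le\mu_{md}$ be the successive minima of this lattice with
  respect to the archimedean part of $\BB$. Multiplication by an integral basis
  shows that $\mu_1\asymp\mu_d$ and, if $m=2$, that $\mu_{d+1}\asymp\mu_{2d}$.
  Minkowski's second theorem gives $\prod_i\mu_i\asymp V^{-1}$, and a shortest
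  vector $w$ satisfies $\mu_1^{-d}\ll V(\BB,w)\le V^*$.

  In the coordinates given by a reduced basis, we count the integral points of a
  semi-algebraic subset of a rectangular region with sides $O(\mu_i^{-1})$. By
  Davenport's lemma \cite{Dav}, the error is bounded by $1$ and the volumes of
  the projections to proper coordinate subspaces. It is therefore
  $\ll\max_{0\le j<md}(\mu_1\cdots\mu_j)^{-1}$, which gives both bounds.
\end{proof}

Both bounds decrease when the box is replaced by a smaller one. We also note two
consequences. A box of size $V$ in $\Ad$ contains $O(V)$ nonzero elements of
$K$. A translate of a box in $\Ad^2$ contains $O(1+V+V^*)$ points of $K^2$, and
$O(1+V^*)$ of them lie on any given line.

\section{Passage to the affine plane}\label{sec:passage}

\subsection{The boundary}
We use the classification in \cite{BW}. The singular point of $S$ is unique,
hence rational, and its tangent cone is a double plane. Thus $S$ has an equation
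$x_0x_1^2=C(x_1,x_2,x_3)$ over $K$. Its part $x_1\ne0$ is the affine plane,
embedded by $u\mapsto(g(u):1:u_1:u_2)$ for a cubic polynomial $g$.

The leading form of $g$ has three distinct roots, a double root or a triple root
in types $\Dfour$, $\Dfive$, $\Esix$, respectively. We may make affine
substitutions in $u$, scale $g$, and add affine functions to $g$. This leads to
the normal forms
\begin{align*}
  \Dfour&:\quad g=N_{F|K}(u_1-\theta u_2+\kappa)=\lambda_1\lambda_2\lambda_3,\\
  \Dfive&:\quad g=yz,\quad\text{where }u=(t,y)\text{ and }z:=y+t^2,\\
  \Esix&:\quad g=y^2+t^3,\quad\text{where }u=(t,y).
\end{align*}
Here $F=K[\theta]$ is a cubic \'etale algebra, $\theta,\kappa\in\OO_F$, and the
$\lambda_\sigma$ are the conjugates of $u_1-\theta u_2+\kappa$. (The quadratic
part of the norm depends linearly and bijectively on $\kappa\in F$.) The height
is $H(u)=\prod_vH_v(u)$, where $H_v(u):=\|M(g(u),1,u_1,u_2)\|_v$ for a fixed
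$M\in\mathrm{GL}_4(K)$.

The surface $\tS$ arises from $\PP^2$ by six blow-ups at infinity. The complement
of the affine plane is a tree of seven smooth rational curves, consisting of a
center $\Gamma_0$ and three arms. In the following table, each curve $\Gamma$ is
represented by the pole orders $(b_1(\Gamma),b_2(\Gamma),b_3(\Gamma))$ of three
functions $\varphi_1,\varphi_2,\varphi_3$. Arms are listed from the center
outwards.
\begin{equation*}\small
  \begin{array}{c|c|c|c}
    &\Dfour&\Dfive&\Esix\\\hline
    \varphi_1,\varphi_2,\varphi_3&\lambda_1,\lambda_2,\lambda_3&t,y,z&t,y,g\\
    \Gamma_0&(1,1,1)&(1,2,2)&(2,3,6)\\
    \text{arm 1}&(0,1,1),(-1,1,1)&(0,1,1)&(1,2,4),(0,1,2)\\
    \text{arm 2}&(1,0,1),(1,-1,1)&(1,1,2),(1,0,2),(1,-1,2)&(1,1,3)\\
    \text{arm 3}&(1,1,0),(1,1,-1)&(1,2,1),(1,2,0)&(2,3,5),(2,3,4),(2,3,3)
  \end{array}
\end{equation*}
The curve $\varphi_i=0$ meets only one of the seven, namely the end of arm $i$.
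Let $a(\Gamma)\ge1$ be the pole order of $g$ along $\Gamma$. Then
$\sum a(\Gamma)\Gamma$ is both the pull-back of the plane $x_1=0$ and the polar
divisor of $\dd u_1\wedge\dd u_2$. The lines of $S$ that meet the affine plane
are $\lambda_\sigma=0$ in type $\Dfour$ and $y=0$ in type $\Dfive$. There are none
in type $\Esix$. Those among them that are defined over $K$ will be called
\emph{interior lines}.

The seven curves form a basis of $\Pic\tS_{\overline K}$, which is therefore a
permutation module and has trivial $H^1$. They fall into $\rho$ Galois orbits,
indexed by $0\le j<\rho$, with fields of definition $K_j$. Hence
$L(s)=\prod_j\zeta_{K_j}(s)$. In type $\Dfour$, we have $\rho=2r+1$, where $r$ is
the number of field factors of $F$. We regard $a$ as a vector in $\ZZ^\rho$, and
likewise $b_i$ if $\varphi_i=0$ is an interior line.

The effective cone is generated by the orbit sums of the negative curves
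\cite{DJT}. By the table, the sum of two or three of the lines $\lambda_\sigma=0$
is equivalent to an effective boundary divisor. The dual of the effective cone
is thus
\begin{equation*}
  P:=\{\xi\in\RR_{\ge0}^\rho\mid b_i\cdot\xi\ge0
  \text{ for every interior line }\varphi_i=0\},
\end{equation*}
and the factors of Peyre's constant are
\begin{equation}\label{eq:constants}
  \alpha(\tS)=\frac1{(\rho-1)!}\int_Pe^{-a\cdot\xi}\dd\xi,\qquad
  \omega_v=\int_{K_v^2}\frac{\dd u}{H_v(u)}.
\end{equation}
For the split surfaces of types $\Dfour$, $\Dfive$, $\Esix$, this gives
$\alpha(\tS)=1/23040$, $1/230400$, $1/6220800$.

\subsection{Cells}
Fix a sufficiently large finite set $\Sigma$ of places, containing those above
$2$, $3$ and $\infty$. The other places are called \emph{good}.

An \emph{index} at $v$ is a tuple $n=(n_\Gamma)$ of nonnegative integers whose
support is empty, one curve, or two adjacent curves, all defined over $K_v$. Put
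$|n|:=\sum n_\Gamma$, and extend $a$ and the $b_i$ linearly to indices. We say
that $u\in K_v^2$ \emph{has index} $n$ if
\begin{equation}\label{eq:index}
  |\varphi_i(u)|_v\asymp p_v^{b_i(n)}\qquad(i=1,2,3),
\end{equation}
where $\asymp$ is weakened to $\ll$ if $n$ vanishes outside the end of arm $i$. At
good places, the implied constants are $1$.

\begin{lemma}\label{lem:cells}
  With suitable constants at $v\in\Sigma$, every $u\in K_v^2$ has an index $n$,
  and then $H_v(u)\asymp p_v^{a(n)}$. The points of index $n$ have volume
  $\ll p_v^{a(n)-|n|}$. At good places, the index is unique and these implied
  constants are $1$. There, the volume is $p_v^{a(n)-1}(1+O(1/p_v))$ if $|n|=1$.
\end{lemma}

\begin{proof}
  Take for $n_\Gamma$ the order of contact of $u$ with $\Gamma$. At a good place,
  this is an intersection number on a smooth model. At $v\in\Sigma$, it is a
  rounded local height, replaced by $0$ below a fixed threshold. Conjugate curves
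  are disjoint, so only curves defined over $K_v$ occur. The divisors of the
  $\varphi_i$ and of $x_1$ give \eqref{eq:index} and the size of $H_v$.
  Uniqueness is read off from the table.

  The volumes follow by writing $\dd u$ in local coordinates along the boundary.
  At a good place, we obtain $p_v^{a(n)-|n|}$ times $(1-1/p_v)^2$ if the support
  consists of two curves. If it is one curve that meets $c$ others, the factor is
  $(1-1/p_v)(p_v+1-c)/p_v$.
\end{proof}

At $v\in\Sigma$, any two indices of a point differ by $O(1)$, and we keep the
first one in some ordering. Then each $K_v^2$ is partitioned into \emph{cells}
$Y_v(n)$, which are semi-algebraic if $v\mid\infty$.

For a family $\nu=(n_v)_v$ of indices, almost all zero, let $\omega(\nu)$ be the
number of $v$ with $n_v\ne0$. Put
\begin{equation*}
  N_j:=\prod_v\prod_{\Gamma\text{ in orbit }j}p_v^{n_{v,\Gamma}},\quad
  h:=\prod_jN_j^{a_j},\quad V:=\prod_jN_j^{a_j-1},\quad
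  N_\Sigma:=\prod_{v\in\Sigma}p_v^{|n_v|}.
\end{equation*}
For each interior line $\varphi_i=0$, put $Q_i:=\prod_vp_v^{b_i(n_v)}$. This is a
monomial in the $N_j$. Finally, let
\begin{equation*}
  \Omega_\nu:=\Big\{u\in\prod_vY_v(n_v)\Bigm| H(u)\le B\Big\},\qquad
  Z_\nu:=|U(K)\cap\Omega_\nu|.
\end{equation*}
Then $N_{U,H}(B)=\sum_\nu Z_\nu$ and $\vol\Omega_\nu\ll V$. We consider only
families with $h\ll B$, since $\Omega_\nu$ is empty otherwise. By the product
formula,
\begin{equation}\label{eq:wall}
  Z_\nu\ne0\quad\Longrightarrow\quad Q_i\gg1\text{ for every interior line}.
\end{equation}

\begin{prop}\label{prop:comparison}
  We have
  \begin{equation*}
    N_{U,H}(B)=\sum_{\nu:\ Q_i\ge1\text{ for all }i}\vol\Omega_\nu+O(\EE).
  \end{equation*}
\end{prop}

\section{Summations}\label{sec:summations}

In this section, we prove Proposition \ref{prop:comparison}.

\subsection{Blocks}
A \emph{block} is the set of all $\nu$ with given components at $\Sigma$ for which
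the good part of each $N_j$ lies in a given dyadic interval $[X_j,2X_j)$. Its
\emph{weight} is $W:=N_\Sigma^{-1/2}h$, evaluated at one of its members. The good
part of $\nu$ is determined by a tuple of ideals in the fields $K_j$. Hence, for
every fixed $c$,
\begin{equation}\label{eq:block}
  \sum_{\nu\text{ in a block}}N_\Sigma^{1/2}V\ll W,\qquad
  \sum_{\nu\text{ in a block}}c^{\omega(\nu)}V\ll W\LL^{O(1)}.
\end{equation}

In type $\Dfive$, we number the curves $\Gamma_0,\dots,\Gamma_6$ in the order of
the table, and put
\begin{equation*}
  Q:=Q_2=N_0^2N_1N_2N_5^2N_6^2/N_4,\qquad Q':=N_0N_1N_2N_5N_6/N_4.
\end{equation*}

Let $A$ be a large constant. Exponents written as $O(1)$ will never depend on $A$.
A block is \emph{exceptional} if $N_\Sigma>\LL^4$, or if one of the monomials
$N_j$, $Q_i$, $Q'$ takes a value in $[\LL^{-A},\LL^A]$ on it. The other blocks
are \emph{regular}.

For fixed components at $\Sigma$, the weights have sum
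$\ll N_\Sigma^{-1/2}B\LL^{\rho-1}$. None of the above monomials is a power of $h$,
so confining one of them to $[\LL^{-A},\LL^A]$ replaces a factor $\LL$ by
$\log\LL$. The sum of $N_\Sigma^{-1/4}$ over the components at $\Sigma$ converges.
Therefore
\begin{equation}\label{eq:weights}
  \sum W\ll B\LL^{\rho-1},\qquad \sum_{\text{exceptional}}W\ll\EE,\qquad
  \sum W/X_j\ll B\LL^{\rho-2}.
\end{equation}

Call a regular block \emph{inner} if $Q_i>\LL^A$ on it for all interior lines. By
\eqref{eq:wall}, the other regular blocks contribute to neither side of
Proposition \ref{prop:comparison}. In view of \eqref{eq:block} and
\eqref{eq:weights}, it remains to prove
\begin{align}
  \sum_{\nu\text{ in exceptional blocks}}Z_\nu&\ll\EE,\label{eq:upper}\\
  \sum_{\nu\text{ in inner blocks}}(Z_\nu-\vol\Omega_\nu)&\ll\EE.\label{eq:asymptotic}
\end{align}
We call an error term \emph{negligible} if its sum over each inner block is
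$\ll W\LL^{O(1)-A/(10d)}$. For large $A$, such terms are admissible in
\eqref{eq:asymptotic}.

The places in $\Sigma$ are harmless in regular blocks. There, the component of
$\Omega_\nu$ at $\Sigma$ is a disjoint union of $\LL^{O(1)}$ sets. Each is the
product of a semi-algebraic set of diameter $\LL^{O(1)}$ with balls of size
$\LL^{-O(1)}$ at the finite places of $\Sigma$. Indeed, the cells and the $H_v$ are
defined by absolute values of fixed polynomials. We apply Lemma \ref{lem:box} to
each of these sets. This costs a factor $\LL^{O(1)}$ in the error terms, which we
include without further comment.

\subsection{The summation for $\Esix$}
If $n_v$ vanishes on arm $3$, then $t$ and $y$ lie in balls of sizes
$p_v^{b_1(n_v)}\ge1$ and $p_v^{b_2(n_v)}\ge1$. Suppose that it does not, and that
$v$ is good. Then $-t$ is a square, so $t$ lies in $(p_v-1)/2$ balls of size
$p_v^{b_1(n_v)-1}\ge1$. For given $t$, the variable $y$ lies in two balls of size
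$p_v^{b_3(n_v)-b_2(n_v)}\ge1$. At $v\in\Sigma$, we need $O(1)$ such balls for each
variable. In every case, the product of the numbers and sizes of the balls is at
most $p_v^{a(n_v)-|n_v|}$, up to a constant at $\Sigma$. Counting $y$ and then $t$
gives $Z_\nu\ll V$, and \eqref{eq:upper} follows.

Now let $v$ be good and $e:=n_{v,\Gamma_0}$. By \eqref{eq:index} and the table,
the fiber of $Y_v(n_v)$ over any $t$ is a union of balls of size $p_v^e$.
Moreover, its volume is constant as $t$ varies in a ball of size $p_v^e$. If
$b_1(n_v)=0$, this is clear, since the cell is a product with first factor
$\OO_v$. Otherwise, it follows from $b_1(n_v)-1\ge e$ and the invariance of the
cell under $(t,y)\mapsto(\epsilon^2t,\epsilon^3y)$ for $\epsilon\in\OO_v^\times$.

In a regular block, we apply Lemma \ref{lem:box} with $m=1$ to the sum over $y$.
We then apply it to the sum over $t$, under the integral over $y$ at the places in
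$\Sigma$. This yields
\begin{equation*}
  Z_\nu=\vol\Omega_\nu+O\big(VN_0^{-1/d}\LL^{O(1)}\big).
\end{equation*}
As $N_0>\LL^A$, the error is negligible, and \eqref{eq:asymptotic} holds.

\subsection{The summation for $\Dfour$}
Let $m_\sigma$ be the linear part of $\lambda_\sigma$. An index at $v$ has entries
$i,j,k$, with $ik=0$, at the center and the two curves of some arm $\sigma$. Its
cell lies in a translate of
\begin{equation*}
  \BB_v:=\{w\in K_v^2\mid |w_2|_v\le p_v^{i+j+k},\ |m_\sigma(w)|_v\le p_v^{i-k}\},
\end{equation*}
enlarged by a constant factor if $v\in\Sigma$. For $j=k=0$, we read this as
$\|w\|_v\le p_v^i$. At a good place, inclusion--exclusion in \eqref{eq:index}
writes the characteristic function of the cell as a signed sum of at most eight characteristic functions of translates of boxes contained in
$\BB_v$. The box $\BB=\prod_v\BB_v$ has size $\asymp\prod_vp_v^{2i+j}=V$.

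If $w\in K^2\smallsetminus\{0\}$ and $m_\sigma(w)=0$, then $\lambda_\sigma=0$ is an
interior line and $V(\BB,w)\asymp V/Q_\sigma$. Let $V^{**}$ be the maximum of
$V(\BB,w)$ over all other $w$. We call $\nu$ \emph{skew} if $V^{**}\ge V^{9/10}$.

\begin{lemma}\label{lem:skew}
  We have $\sum_{\nu\text{ \rm skew}}V^{**}V^{1/10}\ll B\LL^{\rho-2}$.
\end{lemma}

\begin{proof}
  Consider the free abelian monoid on the pairs $(v,\sigma)$ with $m_\sigma$
  defined over $K_v$, and give $(v,\sigma)$ the norm $p_v$. Its elements
  supported at good places are ideals of $\OO_F$. For $w\in\PP^1(K)$ with all
  $m_\sigma(w)\ne0$, let $\id s(w)$ be the element with exponents
  \begin{equation*}
    s_{v,\sigma}:=\max\big\{0,\lfloor\log_{p_v}(\|w\|_v/|m_\sigma(w)|_v)\rfloor\big\}.
  \end{equation*}
  It agrees with $\id m(w)$ at the good places, and the product formula gives
  $\N\id s(w)\asymp H(w)^3$.

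  Let $\id d$ be supported at good places, and let $1\le X,Y\le B^{O(1)}$. We
  first count the pairs $(w,\id c)$ with $H(w)\le Y$, $\N\id c\ge X$ and
  $\id d\id c^2\mid\id s(w)$. Writing $\id s(w)=\id d\id c^2\id z$, we have
  $\N\id z\ll Y^3/(X^2\N\id d)$. Let $\id z'$ be the good part of $\id z$. For
  fixed $\id z$, we apply Theorem \ref{thm:squares} with $\id n$ equal to
  $\id d\id z'$ times one of the $O(1)$ squarefree ideals above $\Sigma$. This
  leaves $\ll\tau(\id d\id z')(1+(Y/\N(\id d\id z'))^{1/2})$ pairs. We sum over
  $\id z'$ using $\sum_{\N\id z'\le T}\tau(\id z')\ll T(\log2T)^{2r-1}$. The sums
  over the exponents of $\id z$ at $\Sigma$ are then convergent geometric series.
  The number of pairs is therefore
  \begin{equation}\label{eq:pairs}
    \ll\frac{\tau(\id d)}{\N\id d}\Big(\frac{Y^2}{X}+\frac{Y^3}{X^2}\Big)\LL^{2r-1}.
  \end{equation}

  Now let $\nu$ be skew and $V(\BB,w)=V^{**}$. At each place, let
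  $s:=s_{v,\sigma}$, or $s:=0$ if $j=k=0$, and put
  \begin{equation*}
    k_1:=\min\{k,\lfloor s/2\rfloor\},\qquad k':=k-k_1,\qquad
    s':=\min\{s,j+2k\}-2k_1.
  \end{equation*}
  Then $0\le s'\le j+k'$. Let $\id c$ have the exponents $k_1$ at all places, and
  let $\id d$ have the exponents $s'$ at the good places. We have
  $\id d\id c^2\mid\id s(w)$ and
  \begin{equation*}
    V^{**}\ll\frac{G\,\N\id c}{H(w)},\quad h=h'\,\N\id c,\quad\text{where}\quad
    G:=\prod_vp_v^{i-k'+s'},\quad h':=\prod_vp_v^{3i+2j+k'}.
  \end{equation*}

  Fix the data $(i,j,k',s')$ at all places, together with $\sigma$ wherever
  $j+k'>0$. They determine $V$, $G$, $h'$ and $\id d$, and together with $\id c$
  they determine $\nu$. We apply \eqref{eq:pairs} to dyadic ranges with
  $X\ll B/h'$ and $Y\ll GXV^{-9/10}$. The contribution of these data is
  \begin{equation*}
    \ll B\LL^{2r-1}\cdot\frac{\tau(\id d)}{h'\,\N\id d}
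    \big(G^2V^{-4/5}+G^3V^{-17/10}\big).
  \end{equation*}
  Both terms are products of local factors. As $s'\le j+k'$, the factor at $v$ is
  at most $(s'+1)p_v^{-17(i+j+k')/10}$ if $v$ is good, and at most
  $p_v^{-7(i+j+k')/10}$ if $v\in\Sigma$. Hence the sum over all data converges.
  Finally, $2r-1=\rho-2$.
\end{proof}

By Lemma \ref{lem:box} and \eqref{eq:wall}, we always have $Z_\nu\ll V+V^{**}$.
For skew $\nu$, both $Z_\nu$ and $\vol\Omega_\nu$ are therefore
$\ll V^{**}V^{1/10}$, and Lemma \ref{lem:skew} applies. For the other $\nu$, we
have $Z_\nu\ll V$. This proves \eqref{eq:upper}.

If $\nu$ is not skew and lies in an inner block, then $V\ge N_0>\LL^A$ and
$V^*(\BB)\ll V\LL^{-A/10}$. We apply Lemma \ref{lem:box} to each term of the
inclusion--exclusion and remove the $O(1+V^*(\BB))$ points on lines. Hence
\begin{equation*}
  Z_\nu=\vol\Omega_\nu+O\big(8^{\omega(\nu)}V\LL^{O(1)-A/(10d)}\big).
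\end{equation*}
The error is negligible, and \eqref{eq:asymptotic} follows.

\subsection{The first summation for $\Dfive$}
Call a place $v$ \emph{parabolic} if $n_v$ is nonzero and supported on
$\Gamma_0,\Gamma_5,\Gamma_6$. With $m:=b_1(n_v)=|n_v|$ and $k:=b_3(n_v)$, we then
have
\begin{equation*}
  |t|_v\asymp p_v^m,\qquad |y|_v\asymp p_v^{2m},\qquad |z|_v\ll p_v^k,\qquad
  a(n_v)-|n_v|=m+k.
\end{equation*}
Let $q$ be the product of the $p_v^m$ over all parabolic places, and let $\id q$
be the product of the $\p^m$ over the good ones. Then $q\le N_0N_5N_6$ and
$q\le N_\Sigma\N\id q$.

At any other place, $a(n_v)-|n_v|=b_1(n_v)+b_2(n_v)$, and the cell lies in
\begin{equation*}
  \BB_v:=\{w\mid |w_1|_v\ll p_v^{b_1(n_v)},\ |w_2|_v\ll p_v^{b_2(n_v)}\}.
\end{equation*}
If this place is good, the cell is a product of two sets, each of which is a ball
or a difference of two balls around $0$. Let $T_i$ be the product of the
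$p_v^{b_i(n_v)}$ over the non-parabolic places, and let $V_0:=T_1T_2$. The table
shows that
\begin{equation}\label{eq:sizes}
  T_1\ge N_2N_4,\qquad qT_2\ge Q',\qquad V_0\ge N_2^2.
\end{equation}

\begin{lemma}\label{lem:first}
  The blocks containing some $\nu$ with $Q'\ge1$ contribute $O(\EE)$ to
  \eqref{eq:upper} and to \eqref{eq:asymptotic}.
\end{lemma}

\begin{proof}
  At a parabolic place, we attach to $u=(t,y)$ the box
  \begin{equation*}
    \BB_v:=\{w\mid |w_1|_v\le1,\ |w_2+2tw_1|_v\le1\}.
  \end{equation*}
  Translation by $w$ changes $z$ by $w_2+2tw_1+w_1^2$. At a good place, the cell
  is therefore a disjoint union of at most $p_v^{m+k}$ sets $u+\BB_v$. Each of
  the $\phi(\p^m)$ classes of $t$ modulo $\OO_v$ occurs equally often among them.
  At $v\in\Sigma$, the cell is covered by $O(p_v^{m+k})$ such sets. In this way,
  $\Omega_\nu$ is covered by $O(V/V_0)$ translates of boxes $\BB$ of size
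  $\asymp V_0$. We estimate the mean of $V^*(\BB)$ over these translates.

  For the coordinate directions, \eqref{eq:sizes} gives
  \begin{equation*}
    V(\BB,(0,1))\ll T_2\le V_0/N_2,\qquad V(\BB,(1,0))\ll T_1/q\le V_0/Q'.
  \end{equation*}
  Suppose that $V(\BB,w)\ge T$ with $w_1w_2\ne0$. By Minkowski's theorem, we may
  scale $w$ so that it lies in $\BB$ shrunk by a factor $O(1/T)$ at one
  archimedean place. Then $w_1$ and $w_2$ lie in boxes in $\Ad$ of sizes
  $O(T_1/T)$ and $O(qT_2/T)$ that do not depend on the translate.

  Let $\id e$ be the greatest common divisor of $w_1$ and $\id q$. The conditions
  $w_2+2tw_1\in\OO_\p$, for $\p\mid\id q$, reduce the size of the box for $w_2$
  by the factor $\N\id e$ as well. For given $w$, they hold for a proportion at
  most $\N\id e/\phi(\id q)$ of the translates. Hence the proportion of
  translates for which such a $w$ exists is
  \begin{equation*}
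    \ll\sum_{\id e\mid\id q}\frac{\N\id e}{\phi(\id q)}\cdot
    \frac{qT_1T_2}{T^2\N\id e^2}\ll\frac{N_\Sigma V_0(\log\LL)^2}{T^2}.
  \end{equation*}
  Integrating over $T$, we find that the mean of $V^*(\BB)/V_0$ is
  \begin{equation*}
    \ll\eta:=\frac1{Q'}+\frac{N_\Sigma^{1/2}\log\LL}{N_2}.
  \end{equation*}

  Thus $Z_\nu\ll V(1+\eta)$. Since $Q'\gg1$, this suffices for \eqref{eq:upper},
  by \eqref{eq:block} and \eqref{eq:weights}. In an inner block, we have
  $\eta\ll\LL^{3-A}$. We use inclusion--exclusion at the good non-parabolic
  places, apply Lemma \ref{lem:box} to each translate, and remove the points on
  the line $y=0$. By H\"older's inequality,
  $Z_\nu-\vol\Omega_\nu\ll4^{\omega(\nu)}V\eta^{1/d}\LL^{O(1)}$, which is
  negligible.
\end{proof}

\subsection{The second summation for $\Dfive$}
In the remaining blocks, $Q'<1$, so $N_4>q$. Here we sum over $t$ first. The
resulting quadratic characters in $y$ are removed by summing over the factor of
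$y$ that belongs to $\Gamma_4$.

Let $\id c:=\prod_{\p\notin\Sigma}\p^{n_{\p,\Gamma_4}}$, so that
$\N\id c\asymp X:=X_4$. Let $\nu'=(n_v')_v$ arise from $\nu$ by setting these
exponents to zero. Note that $V$ depends only on $\nu'$. Put
$\id y:=\prod_{\p\notin\Sigma}\p^{b_2(n'_\p)}$. For a point counted by $Z_\nu$, the
good part of $y\id y$ equals $\id c\id w$ for some ideal $\id w$. The product
formula gives
\begin{equation}\label{eq:cofactor}
  \N\id c\,\N\id w=\N\id y\prod_{v\in\Sigma}|y|_v,\qquad \N\id w\ll Q.
\end{equation}
For fixed $\nu'$, we may thus sum over $(\id w,y)$ instead of $(\id c,y)$.

\begin{lemma}\label{lem:second_upper}
  The sum of $Z_\nu$ over a block with $Q'<1$ is $O(W)$.
\end{lemma}

\begin{proof}
  Fix $\nu'$, and let $l$ be the number of good places at which $n_v$ does not
  vanish on arm $3$. For given $y$ and $\id c$, the variable $t$ lies in $O(2^l)$
  adelic balls of size $V/Q\ge N_4/N_6\ge1$. It therefore takes $O(2^lV/Q)$
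  values.

  Fix $\id w$. By \eqref{eq:cofactor} and the bounds $|y|_v\ll p_v^{b_2(n_v)}$ at
  $v\in\Sigma$, the variable $y$ lies in one of $\ll(\log(2+Q/\N\id w))^{O(1)}$
  boxes of size $\asymp X$. At each of the $l$ places above, $-y$ is a square of
  given valuation. This restricts $y$ to fewer than half of the residue classes.

  The product of the norms of these $l$ primes is at most $q\ll XN_\Sigma$, and
  each norm exceeds $4$. After omitting at most $\lceil\log_4N_\Sigma\rceil$ of
  them, the product is $O(X)$. Hence each box contains
  $O(2^{-l}N_\Sigma^{1/2}X)$ possible values of $y$. Summing over $\id w$, we obtain
  \begin{equation*}
    \sum_{\id c}Z_\nu\ll Q\cdot2^{-l}N_\Sigma^{1/2}X\cdot2^lV/Q=N_\Sigma^{1/2}XV.
  \end{equation*}
  There are $O(\prod_{j\ne4}X_j)$ choices for $\nu'$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:second_asymptotic}
  The sum of $Z_\nu-\vol\Omega_\nu$ over an inner block with $Q'<1$ is negligible.
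\end{lemma}

\begin{proof}
  We have $Q>\LL^A$ and $N_4>q\LL^A$. For given $\nu$, there are $O(Q)$ values of
  $y\in K$, and we fix one. At a good parabolic place, the fiber of the cell is a
  union of at most $2p_v^k$ balls of size $p_v^{-m}$. At the other good places, we
  use inclusion--exclusion. We apply Lemma \ref{lem:box} to the resulting adelic
  balls, the largest of which have size $T_1/q>\LL^A$, up to a factor
  $\LL^{O(1)}$. This replaces the number of $t$ by
  \begin{equation*}
    \Phi_\nu(y):=\vol\{t\in\Ad\mid(t,y)\in\Omega_\nu\},
  \end{equation*}
  with an error $\ll2^{\omega(\nu)}(V/Q)\LL^{O(1)-A/d}$. The total error is
  negligible, and so is the term $y=0$.

  The cells at good places are invariant under
  $(t,y)\mapsto(\epsilon t,\epsilon^2y)$ for $\epsilon\in\OO_v^\times$. Hence
  \begin{equation*}
    \Phi_\nu(y)=\Phi^0_\nu(y)\prod_{\p\mid\id q}(1+\epsilon_\p\chi_\p(y)).
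  \end{equation*}
  Here $\chi_\p(y)=\pm1$ according as $y$ is a square in $K_\p$ or not, and
  $\epsilon_\p\in[-1,1]$ depends only on $n_\p$. At the good places, $\Phi^0_\nu$
  depends only on the valuations of $y$, and it is a constant multiple of the
  characteristic function of a ball or of a difference of two balls. The
  integral of $\Phi_\nu^0$ over $\Ad$ is $\vol\Omega_\nu$. Applying Lemma
  \ref{lem:box} under the integral over $t$ at the places in $\Sigma$ gives
  \begin{equation*}
    \sum_{y\in K}\Phi_\nu^0(y)=\vol\Omega_\nu+O\big(4^{\omega(\nu)}VQ^{-1/d}\LL^{O(1)}\big),
  \end{equation*}
  and this error is negligible.

  It remains to fix $\nu'$ and a nonempty product $\chi$ of the $\chi_\p$, and to
  estimate
  \begin{equation*}
    \Xi:=\sum_{\id c}\sum_{y\ne0}\Phi_\nu^0(y)\chi(y).
  \end{equation*}
  The volumes at the good places depend on $\id c$ through the factor
  $\N\id c\sum_{\id e}\mu(\id e)/\N\id e$. Here $\mu$ is the M\"obius function, and
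  $\id e$ runs over the divisors of $\id c$ that are coprime to the support of
  $\nu'$. We fix $\id w$, $\id e$ and the valuations of $y$ at the finite places
  of $\Sigma$. There are $\LL^{O(1)}$ choices for the latter.

  By \eqref{eq:cofactor}, $\N\id c$ is now a semi-algebraic function of the
  archimedean components of $y$. We write the weight $\N\id c$ as the integral of
  the characteristic function of $\N\id c\ge x$ over $0\le x\le2X$. For fixed $x$
  and fixed $t$ at the places in $\Sigma$, the height and block conditions on $y$
  are semi-algebraic.

  The conditions at the good places prescribe or bound the valuations of $y$. We
  use inclusion--exclusion, and split into residue classes at the primes dividing
  $\id q$. Let $Y:=QX/\N\id w$, so that $Y\gg X\gg\N\id q\,\LL^{A-4}$. Up to a factor
  $\LL^{O(1)}$, this bounds the size of the box containing $y$. The main terms in
  Lemma \ref{lem:box} cancel, because $\chi$ has mean zero. The error terms sum to
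  \begin{equation*}
    \ll2^{\omega(\nu')}\N\id q\,(Y/\N\id q)^{1-1/d}\LL^{O(1)}
    \ll2^{\omega(\nu')}Y\LL^{O(1)-A/d}.
  \end{equation*}
  This is to be multiplied by a weight $\ll2^{\omega(\nu')}\LL^{O(1)}V/(Q\,\N\id e)$.
  Summing over $\id w$ and $\id e$ gives
  $\Xi\ll4^{\omega(\nu')}XV\LL^{O(1)-A/d}$. The sum of this over the at most
  $2^{\omega(\nu')}$ characters $\chi$ and over $\nu'$ is negligible.
\end{proof}

Lemmas \ref{lem:first}--\ref{lem:second_asymptotic} prove \eqref{eq:upper} and
\eqref{eq:asymptotic} in type $\Dfive$. This completes the proof of Proposition
\ref{prop:comparison}.

\section{Proof of the main theorem}\label{sec:proof_main}

We evaluate the sum of volumes in Proposition \ref{prop:comparison}, starting with
the good places. Let $\varrho:=\lim_{s\to1}(s-1)^\rho L(s)$ and
\begin{equation*}
  c_0:=\alpha(\tS)\,\varrho\prod_{\p\in\Sigma}\frac1{L_\p(1)}
  \prod_{\p\notin\Sigma}\frac{\omega_\p}{L_\p(1)}.
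\end{equation*}

\begin{lemma}\label{lem:volume}
  Let $X\ge1$, and let $s=(s_i)$ be a real vector indexed by the interior lines.
  If $\nu$ runs over the families supported at good places with $h\le X$ and
  $\log Q_i\ge s_i$ for all $i$, then
  \begin{equation*}
    \sum_\nu\prod_{v\notin\Sigma}\vol Y_v(n_v)
    =c_0X(\log X)^{\rho-1}+O\big((1+|s|)X(\log2X)^{\rho-2}\big).
  \end{equation*}
\end{lemma}

\begin{proof}
  The curves in orbit $j$ that are defined over $K_\p$ correspond to the primes of
  $K_j$ of relative degree one above $\p$. Thus $\nu$ corresponds to a tuple
  $(\id n_j)_j$ of ideals with $\N\id n_j=N_j$. Write the summand as
  $\vartheta((\id n_j)_j)V$, and put $\vartheta=0$ on all other tuples.

  By Lemma \ref{lem:cells}, $\vartheta$ is multiplicative over the primes of $K$
  and takes values in $[0,1]$. Its value at a single good prime of relative degree
  one is $1+O(1/\N\p)$. Hence $\vartheta=1*\vartheta'$, where
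  $\sum|\vartheta'((\id e_j)_j)|\prod_j\N\id e_j^{-3/4}$ converges. Since
  $\omega_\p=\sum_n\vol Y_\p(n)\N\p^{-a(n)}$ for good $\p$, we have
  \begin{equation}\label{eq:euler}
    \sum_{(\id e_j)}\frac{\vartheta'((\id e_j)_j)}{\prod_j\N\id e_j}
    =\prod_{\p\in\Sigma}\frac1{L_\p(1)}\prod_{\p\notin\Sigma}\frac{\omega_\p}{L_\p(1)}.
  \end{equation}

  Consider first the sum with $\vartheta$ replaced by $1$. The number of ideals of
  $K_j$ of norm at most $x$ is $\varrho_jx+O(x^{1-\delta})$ for some $\delta>0$,
  where $\prod_j\varrho_j=\varrho$. When the other variables are fixed, $N_j$ ranges
  over an interval with upper end at most
  $x_j:=(X/\prod_{l\ne j}N_l^{a_l})^{1/a_j}$. Replacing the sum over $\id n_j$ by an
  integral therefore causes an error $O(x_j^{a_j-\delta})$. Its sum or integral over
  the other variables, with weight $\prod_{l\ne j}N_l^{a_l-1}$, is
  $O(X(\log2X)^{\rho-2})$. Doing this for each $j$ leaves
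  \begin{equation*}
    \varrho\int_{\substack{\xi\ge0,\ a\cdot\xi\le\log X\\ b_i\cdot\xi\ge s_i}}
    e^{a\cdot\xi}\dd\xi
    =\alpha(\tS)\varrho X(\log X)^{\rho-1}+O\big((1+|s|)X(\log2X)^{\rho-2}\big).
  \end{equation*}

  In the convolution with $\vartheta'$, the term of $(\id e_j)_j$ has $X$ replaced by
  $X/\prod_j\N\id e_j^{a_j}$ and $s$ shifted by $O(\log\prod_j\N\id e_j)$. The lemma
  now follows from \eqref{eq:euler} and the convergence noted above.
\end{proof}

For $u\in\prod_{v\in\Sigma}K_v^2$, let $H_\Sigma(u):=\prod_{v\in\Sigma}H_v(u)$. We apply
Lemma \ref{lem:volume} with $X=B/H_\Sigma(u)$, and with $e^{-s_i}$ equal to the part of
$Q_i$ determined by the indices of $u$. Then $|s|\ll\log(2+H_\Sigma(u))$, and the
result is
\begin{equation*}
  \frac{B}{H_\Sigma(u)}\Big(c_0\LL^{\rho-1}
  +O\big(\LL^{\rho-2}(\log(2+H_\Sigma(u)))^{\rho}\big)\Big).
\end{equation*}
This formula also holds if $X<1$, when the sum is empty. By Lemma \ref{lem:cells},
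the function $(\log(2+H_\Sigma))^\rho/H_\Sigma$ is integrable. We integrate over $u$
and include the factor $|\Delta_K|^{-1}$ from the measure on $\Ad^2$. This gives
\begin{equation*}
  \sum_{\nu:\ Q_i\ge1\text{ for all }i}\vol\Omega_\nu
  =\frac{c_0}{|\Delta_K|}\prod_{v\in\Sigma}\omega_v\cdot B\LL^{\rho-1}+O(B\LL^{\rho-2}).
\end{equation*}
The leading constant is $c_{S,H}$. It is positive, since its Euler product converges
absolutely and has positive factors. Together with Proposition
\ref{prop:comparison}, this proves Theorem \ref{thm:main}.

\end{document}
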